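\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Cherenkov friction for a fast tracer particle]{Cherenkov friction for a fast tracer particle coupled to a Bose scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

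\begin{abstract}
We study a tracer particle that is coupled to a Bose scalar field and moves faster than the waves of that field. For the massless or massive Nelson model with a smooth ultraviolet cutoff, at an arbitrary fixed coupling, we prove that the position and momentum of the particle obey a Fokker--Planck equation with friction in the limit of large initial energy $E$. The approximation is valid up to any fixed fraction, less than one, of the stopping time. During this time of order $E$ bosons are emitted and the direction of motion diffuses by angles of order one. In the limit of large propagation speed we derive the Frank--Tamm friction law down to the Cherenkov threshold. The proof does not estimate Feynman diagrams. It rests on a causality estimate for an exact pull-through formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A particle that crosses a medium faster than the waves of the medium radiates, and therefore slows down. Transport theory summarizes this process by two effective quantities: a stopping power, which fixes the range of the particle, and an angular diffusion constant, which describes how its track bends \cite{FT,Lewis}.

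The usual derivation treats successive emissions as independent random events. The underlying Schr\"odinger evolution, however, is coherent and reversible, and every emitted quantum can be absorbed again. Stopping a fast particle takes a diverging number of emissions. To derive friction one therefore has to control the dynamics for much longer than the time between two emissions.

We solve this problem for the Nelson model \cite{Nelson}. Our starting point is the work of C\'ardenas and Mitrouskas \cite{CM}. They showed that a particle which is slower than the field creates only virtual bosons, whose effect is a change of its dispersion relation. Here we treat the momenta excluded there, for which the bosons are real and the effective dynamics is dissipative.

The Hilbert space is $\mathscr H=L^2(\R^3,dX)\otimes\mathscr F$, where $\mathscr F$ is the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and $[b_k,b_l^*]=\delta(k-l)$. We write $p=-i\nabla_X$ and
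\[
H_f=\int\omega(k)\,b_k^*b_k\,dk,\qquad P_f=\int k\,b_k^*b_k\,dk,\qquad \mathcal N=\int b_k^*b_k\,dk .
\]
The Hamiltonian is
\begin{equation}\label{eq:H}
H=\tfrac12p^2+\mu H_f+\mu^{1/2}\int V(k)\big(e^{ik\cdot X}b_k+e^{-ik\cdot X}b_k^*\big)\,dk ,
\end{equation}
where $\mu>0$ is the propagation speed of the field. This is the Hamiltonian of \cite{CM}, normalized so that $p$ is the velocity. The main example is
\begin{equation}\label{eq:nelson}
\omega(k)=\sqrt{k^2+m^2},\qquad V(k)=g\,\varrho(k)/\sqrt{\omega(k)},
\end{equation}
with $m\ge0$, any real $g\neq0$, and a non-zero real radial cutoff $\varrho\in C_c^\infty(\R^3)$. No infrared regularization is imposed.

We study $\Psi(t)=e^{-itH}\varphi\otimes\Omega$, where $\varphi$ has a momentum of size $\nu\gg1$. The relevant scales of time and length are
\begin{equation}\label{eq:scales}
T=\nu^3/\mu^2,\qquad L=\nu T .
\end{equation}

\subsection{Description of main results}
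We consider two regimes.

\emph{High energies.} Here $H$ is fixed and only the initial momentum grows. Theorem \ref{thm:high} states that at time $t=\tau T$ the observables $(X/L,\,p/\nu)$ have a limiting law $f_\tau(x,y)$. With $r=|y|$, it solves
\[
\partial_\tau f+y\cdot\nabla_xf=\gamma\,\mathrm{div}_y\Big(\frac{y}{r^3}f\Big)+\frac{D}{\mu r^3}\,\Delta_{\mathbb S^2}f ,
\]
with explicit constants $\gamma$ and $D$. The rescaled speed is deterministic and equals $(1-3\gamma\tau)^{1/3}$, while the direction diffuses. The theorem covers every $\tau$ before this speed vanishes.

\emph{Large propagation speed.} Here $\mu=\nu\to\infty$, which is the limit of \cite{Davies,CM}, and the initial velocity is a fixed multiple $r_0>1$ of $\mu$. Theorem \ref{thm:fast} states that on the time scale $t\sim\mu$ the particle decelerates along a straight line, according to the Frank--Tamm law, until it reaches the speed of the field.

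\subsection{Discussion}
To our knowledge, these are the first derivations of a deceleration law in the Nelson model over times with a diverging number of emissions. That number is of order $\nu^2/\mu$. In the first regime no parameter of the Hamiltonian is assumed to be small.

The proof exploits the fact that a fast particle outruns its radiation. An exact formula expresses $b_k\Psi(t)$ through evolutions in which the particle has received one additional kick. If the velocity is confined to a narrow tube, these evolutions depend on the kick like band-limited functions. The memory of the field is then integrable, whatever the other bosons do. This closes a finite hierarchy of estimates, which takes the place of a graph expansion. The confinement is enforced by an absorbing potential in momentum space. Since the true direction of motion is random, we finally write $\Psi(t)$, up to a small error in norm, as a coherent sum of confined evolutions whose tubes never return to their own past.

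\medskip
\textbf{Organization of the article.} Section \ref{sec:main} contains the results. Section \ref{sec:hist} introduces the confined evolutions and the pull-through formula. We derive their effective dynamics in Section \ref{sec:eff} and compute its generator in Section \ref{sec:gen}. The theorems are proved in Section \ref{sec:full}. Section \ref{sec:memory} supplies the memory estimates.

\section{Main results}\label{sec:main}

We impose the following conditions on the field and on the initial datum.

\begin{condition}\label{cond:field}
The functions $\omega\ge0$ and $V\not\equiv0$ are real and radial, and $V(k)=0$ for $|k|\ge\Lambda$, where $\Lambda\geq1$. On $\R^3\setminus\{0\}$, the functions $\omega$ and $V^2$ are smooth and $|\nabla\omega|\le1$. For $0<|k|\le\Lambda$,
\[
|\partial^\beta\omega(k)|\le C_\beta|k|^{1-|\beta|}\quad(|\beta|\ge1),\qquad |\partial^\beta (V^2)(k)|\le C_\beta|k|^{-1-|\beta|}\quad(|\beta|\ge0).
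\]
\end{condition}

\begin{condition}\label{cond:data}
The initial datum is $\Psi_0=\varphi_\nu\otimes\Omega$ with $\|\varphi_\nu\|=1$. There is $y_0\in\R^3$ such that for every $a>0$
\[
\lim_{\nu\to\infty}\Big(\|\1(|p/\nu-y_0|>a)\varphi_\nu\|+\|\1(|X|>aL)\varphi_\nu\|\Big)=0 .
\]
\end{condition}

Condition \ref{cond:field} holds for \eqref{eq:nelson}, and also for optical phonons ($\omega$ constant) with a smooth, compactly supported radial form factor. Condition \ref{cond:data} holds for $\varphi_\nu=e^{i\nu y_0\cdot X}\varphi$ with any normalized $\varphi$. The interaction is $\mathcal N^{1/2}$-bounded and changes $\mathcal N$ by one. Hence $H$ is essentially self-adjoint on the finite-particle vectors in $D(p^2)\cap D(H_f)$; see e.g.\ \cite{Falconi}.

Viewing $\omega$ and $V$ as functions of $\rho=|k|$, we define
\begin{equation}\label{eq:coeff}
\gamma(r)=4\pi^2\int_0^\infty\1\big(\omega(\rho)<r\rho\big)V(\rho)^2\omega(\rho)\,\rho\,d\rho,\qquad
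\gamma=\gamma(\infty),\qquad
D=\pi^2\int_0^\infty V(\rho)^2\rho^3\,d\rho .
\end{equation}

\begin{remark}
The scales \eqref{eq:scales} can be read off from the golden rule. It assigns the rate $2\pi\mu V(k)^2\delta(\mu\omega(k)+k^2/2-k\cdot p)$ to the emission of a boson with momentum $k$. The total rate is of order $\mu/\nu$, and each boson carries an energy of order $\mu$. The energy $\nu^2/2$ is thus spent in a time of order $T$.
\end{remark}

\subsection{High energies}
In \emph{regime I}, $\mu>0$ is fixed, $|y_0|=1$ and $\nu\to\infty$.

\begin{definition}
In regime I, let $y_\tau$ be the diffusion that starts at $y_0$ and has, in polar coordinates, the generator
\begin{equation}\label{eq:LI}
\cL=-\frac{\gamma}{r^2}\,\partial_r+\frac{D}{\mu r^3}\,\Delta_{\mathbb S^2}.
\end{equation}
Its modulus is $r(\tau)=(1-3\gamma\tau)^{1/3}$, and its lifetime is $\tau_*=1/(3\gamma)\in(0,\infty]$. We set $x_\tau=\int_0^\tau y_u\,du$.
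\end{definition}

Our first main result reads as follows.

\begin{theorem}\label{thm:high}
Assume Conditions \ref{cond:field} and \ref{cond:data} in regime I. For every $0\le\tau<\tau_*$, every bounded smooth function $F$ and every $\xi\in\R^3$,
\begin{equation}\label{eq:main}
\lim_{\nu\to\infty}\big\langle\Psi(\tau T),\,F(p/\nu)\,e^{i\xi\cdot X/L}\,\Psi(\tau T)\big\rangle=\E\big[F(y_\tau)\,e^{i\xi\cdot x_\tau}\big].
\end{equation}
In particular, the laws of $p/\nu$ and $X/L$ converge weakly to those of $y_\tau$ and $x_\tau$.
\end{theorem}

\begin{remark}
We add two comments.
\begin{enumerate}
\item In the original units, the limit process loses the energy $\gamma\mu^2/(2E)$ per unit path length, where $E$ is the kinetic energy. Its total path length is $E_0^2/(\gamma\mu^2)$, with $E_0=\nu^2/2$. For \eqref{eq:nelson} one has $\gamma=4\pi^2g^2\int\varrho^2\rho\,d\rho$, with no corrections of higher order in $g$.
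\item For $\gamma>0$, \eqref{eq:LI} gives $\E\,y_\tau=r(\tau)^{1+2D/(\mu\gamma)}y_0$. The mean penetration depth of the limit process is therefore $L/(4\gamma+2D/\mu)$.
\end{enumerate}
\end{remark}

The choice $\omega=0$ is allowed. It yields a quantum counterpart of the theorem of Kesten and Papanicolaou \cite{KP}.

\begin{corollary}\label{cor:random}
Let $0\ne V\in C_c^\infty(\R^3)$ be real and radial. Let $U$ be the centered Gaussian field with covariance $\int V(k)^2e^{ik\cdot(x-x')}dk$, and let $\psi(t)=e^{-it(p^2/2+U)}e^{i\nu y_0\cdot X}\varphi$ with $\|\varphi\|=|y_0|=1$. For every $\tau\ge0$, the disorder-averaged law of $p/\nu$ in the state $\psi(\tau\nu^3)$ converges to that of $y_\tau$, the Brownian motion on $\mathbb S^2$ with generator $D\Delta_{\mathbb S^2}$. The averaged law of $X/\nu^4$ converges to that of $\int_0^\tau y_u\,du$.
\end{corollary}

\subsection{Large propagation speed}
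In \emph{regime II}, $\mu=\nu\to\infty$ and $|y_0|>1$. Thus $T=\mu$ and $L=\mu^2$.

\begin{definition}
In regime II, let $\cL=-\gamma(r)r^{-2}\partial_r$. Let $r(\tau)$ solve
\begin{equation}\label{eq:FT}
\dot r=-\gamma(r)/r^2,\qquad r(0)=|y_0|,
\end{equation}
up to the time $\tau_*\in(0,\infty]$ at which it reaches $1$. We set $y_\tau=r(\tau)y_0/|y_0|$ and $x_\tau=\int_0^\tau y_u\,du$.
\end{definition}

Equation \eqref{eq:FT} is the Frank--Tamm law for a scalar field.

\begin{theorem}\label{thm:fast}
Assume Conditions \ref{cond:field} and \ref{cond:data} in regime II. Then \eqref{eq:main} holds for every $0\le\tau<\tau_*$. In particular, for every $a>0$,
\[
\lim_{\mu\to\infty}\Big(\big\|\1(|p/\mu-y_\tau|>a)\Psi(\tau\mu)\big\|+\big\|\1(|X/\mu^2-x_\tau|>a)\Psi(\tau\mu)\big\|\Big)=0 .
\]
\end{theorem}

For massless fields, $\gamma(r)=\gamma$ when $r>1$. Then $r(\tau)^3=|y_0|^3-3\gamma\tau$, and the threshold is reached at the finite time $\tau_*=(|y_0|^3-1)/(3\gamma)$.

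\begin{remark}
The theorems say nothing about times $\tau\ge\tau_*$, and we obtain no rate of convergence. The smoothness of the cutoff is used in Lemma \ref{lem:decay}, so a sharp cutoff is not covered.
\end{remark}

\subsection{Comparison with previous results}\

\noindent(1) The limit $\mu\to\infty$ goes back to Davies \cite{Davies}. For velocities below the speed of the field, C\'ardenas and Mitrouskas \cite{CM} approximate $\Psi(t)$ in norm by a state without bosons. In the massless case they reach times of order $\mu^{1/2}$, up to logarithms. Theorem \ref{thm:fast} treats the velocities above that speed, for times of order $\mu$.

\smallskip
\noindent(2) Cherenkov radiation in the Nelson model has been studied by spectral methods at small coupling. De Roeck, Fr\"ohlich and Pizzo \cite{DFP} exclude regular embedded mass shells for infrared regular massless fields. For massive fields, Duerinckx and Shirley \cite{DS} prove a Mourre estimate and a decay law for the amplitude of the vacuum. These works establish the instability of the initial state. They do not follow the particle through the subsequent emissions.

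\smallskip
\noindent(3) Erd\H os \cite{Erdos} derived the linear Boltzmann equation for an electron coupled to phonons in the limit of vanishing coupling, on the time scale of finitely many collisions. For weak random potentials, a diverging number of collisions was reached in \cite{ESY,Hernandez}. Diffusion for all times is known for heavy lattice particles that are weakly coupled to a thermal field \cite{DF,DK}. In regime I a single collision is also weak, since the particle is fast. The cascade, however, consists of order $\nu^2$ collisions.

\smallskip
\noindent(4) Friction in classical Hamiltonian models was established by Bruneau and De Bi\`evre \cite{BD} and, for the Cherenkov mechanism, by Fr\"ohlich and Gang \cite{FG}. Kesten and Papanicolaou \cite{KP} proved velocity diffusion for a classical particle in a weak random force field. Bal, Komorowski and Ryzhik \cite{BKR} obtained it for waves, in a regime where the ray approximation is valid throughout. We use no such approximation.

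\smallskip
\noindent(5) From \cite{KP} we borrow the strategy of first modifying the dynamics so that self-intersections are impossible, and then removing the modification with the help of the limit process. Cutoffs on quantum paths were used for a related purpose in \cite{Hernandez}. Pull-through formulas \cite{Frohlich}, complex momentum shifts \cite{CT} and weighted estimates of Agmon type are standard tools. What we add is their combination in Propositions \ref{prop:memory}, \ref{prop:eq} and \ref{prop:conf}.

\section{Histories and the pull-through formula}\label{sec:hist}

In this section we define the confined evolutions and state the two facts about them on which everything else rests. From now on both regimes are treated together. We set
\[
v_*=\lim\mu/\nu\in\{0,1\},\qquad \delta=\tfrac1{20},\qquad \sigma_0=\nu^{-1/4}.
\]
We often use that $C^{-1}\le\mu\le\nu$, so that $T\le C\nu^3$ and $T^{-1}\le\mu\nu^{-2}$.

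\emph{Convention.} All statements are made for large $\nu$. A constant $C$ does not depend on $\nu$ or on the time variables. Unless stated otherwise, it may depend on all objects that are fixed before $\nu\to\infty$. We write $O(\nu^{-\infty})$ for a quantity that is $O(\nu^{-N})$ for every $N$.

Conjugation by $e^{iX\cdot P_f}$ leaves $X$ and $\Psi_0$ unchanged. It turns $p$ into $-i\nabla_X-P_f$, which we continue to call $p$, and it gives
\[
H=\tfrac12p^2+\mu H_f+\mu^{1/2}\phi,\qquad \phi=\int V(k)(b_k+b_k^*)\,dk .
\]
We work in this representation, in which
\begin{equation}\label{eq:shift}
b_kf(p)=f(p-k)b_k,\qquad e^{i\xi\cdot X}f(p)=f(p-\xi)e^{i\xi\cdot X}.
\end{equation}
Functions of $y$ act as operators through $y=p/\nu$.

\subsection{Histories}
Fix $\bar\tau<\tau'<\tau_*$, where $\bar\tau$ is the time at which \eqref{eq:main} is to be proved. Fix also a shell $\cS=\{r_1\le|y|\le r_2\}$ with $v_*<r_1<r(\tau')$ and $r_2>|y_0|$. On $\cS$ we write $\cL=\sum_{1\le|\alpha|\le2}a_\alpha(y)\partial^\alpha$. The coefficients are smooth by Lemma \ref{lem:gen}. Outside $\cS$ we multiply $\cL$ by the square of a smooth radial cutoff. It then comes from a stochastic differential equation on $\R^3$ with smooth, compactly supported coefficients. This does not change the process up to time $\tau'$.

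We introduce a tube radius $\ve\le1$ and a time step $\kappa\le\min(\ve/8,\tau'-\bar\tau)$. Both are independent of $\nu$ and will be chosen in Section \ref{sec:full}. Let $\tau_n=n\kappa$, $t_n=\tau_nT$ and $I_n=[t_n,t_{n+1})$. Let $\chi_c\ge0$, $c\in\frac\kappa2\mathbb Z^3$, be a smooth partition of unity in the variable $y$, with $\chi_c$ supported in the ball $B(c,\kappa)$.

\begin{definition}
A \emph{history} is a sequence $\bc=(c_0,\dots,c_n)$ in $\frac\kappa2\mathbb Z^3$ with $\tau_n\le\bar\tau$. We write $c(u)=c_i$ for $\tau_i\le u<\tau_{i+1}$. The history is \emph{admissible} if $B(c_i,2\ve)\subset\cS$ for all $i$ and
\begin{equation}\label{eq:chord}
\Big|\int_u^{u'}c(s)\,ds\Big|\ge(v_*+8\ve)(u'-u)\qquad\text{for all }0\le u<u'\le\tau_{n+1}.
\end{equation}
\end{definition}

To each point $c$ we attach a modified kinetic energy, a weight and an absorbing potential. Choose smooth nondecreasing functions $f_1,f_2,f_3$ as follows:
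\begin{itemize}
\item $f_1(a)=a^2/2$ on $[0,2]$, $f_1'\le3$, and $f_1$ is constant on $[4,\infty)$;
\item $f_2=1$ on $(-\infty,\frac12]$, and $f_2(a)=a$ on $[2,\infty)$;
\item $f_3=0$ on $[0,\frac14]$, and $f_3=1$ on $[\frac12,\infty)$.
\end{itemize}
With $z=(y-c)/\ve$, the kinetic energy is $e_c(p)=\nu c\cdot p-\frac12\nu^2c^2+\nu^2\ve^2f_1(|z|)$. It satisfies
\begin{equation}\label{eq:e}
e_c=\tfrac12p^2\ \text{ for }|z|\le2,\qquad |\nabla e_c-\nu c|\le3\ve\nu,\qquad |\partial_p^\beta e_c|\le C\nu^{2-|\beta|}\ \ (|\beta|\ge2).
\end{equation}

For $R\ge4$ we set, suppressing the dependence on $c$,
\[
d_R=R^{-1}f_2\big(R(1-|z|^2)\big),\qquad w_R=d_R^{-800},\qquad G_R=C_*f_3(|z|)\,d_R^{-2}.
\]
Then $R^{-1}\le d_R\le1$, and $d_R=R^{-1}$ for $|z|\ge1$. Uniformly in $R$, the function $d_R$ is comparable to $\max(1-|z|^2,R^{-1})$, and $|\partial_y^\beta d_R|\le Cd_R^{1-|\beta|}$. Since $d_R=d_{R'}$ where $1-|z|^2\ge2/R$, we get
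\begin{equation}\label{eq:GR}
G_R\le CG_{R'},\qquad |G_R-G_{R'}|\le CR^{-1}w_{R'}\qquad(R\le R').
\end{equation}
The pointwise limit $G_\infty$ equals $+\infty$ for $|z|\ge1$.

We now fix $C_*$. Let $\mathcal M=\sum_{1\le|\alpha|\le2}m_\alpha(y)\partial^\alpha$ be any operator with real coefficients that are bounded by $1+\max_\alpha\sup_{\cS}|a_\alpha|$ on $\{|z|\le1\}$. We take $C_*$ so large that $|\mathcal Mw_R^2|\le C_*d_R^{-2}w_R^2$ for all such $\mathcal M$ and all $R$. Then
\begin{equation}\label{eq:super}
(\mathcal M-2G_R)\,w_R^2\le C_\ve .
\end{equation}
Indeed, the left side is negative for $|z|\ge\frac12$, and $d_R\ge\frac34$ for $|z|\le\frac12$. Neither $C_*$ nor $C_\ve$ depends on $R$, $c$ or $\kappa$.

In the dynamics we take $R=\nu^\delta$ and define
\[
h_c=e_c-i\Gamma_c,\qquad \Gamma_c=T^{-1}G_{\nu^\delta},\qquad\text{so that}\quad 0\le\Gamma_c\le C\mu\nu^{2\delta-2}.
\]

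\begin{definition}[Kicked evolutions]
Let $\bc$ be a history and let $q:[0,\infty)\to\R^3$ be a right-continuous step function. We define $\Psi^q_\bc(t)$ for $t<t_{n+1}$ by $\Psi^q_\bc(0-)=\Psi_0$ and
\begin{align*}
\Psi^q_\bc(t_i)&=\chi_{c_i}\big((p-q(t_i))/\nu\big)\,\Psi^q_\bc(t_i-),\\
i\partial_t\Psi^q_\bc&=\big(h_{c_i}(p-q(t))+\mu H_f+\mu^{1/2}\phi\big)\Psi^q_\bc\qquad\text{on }I_i .
\end{align*}
We write $\Psi_\bc=\Psi^0_\bc$. We denote by $\cQ_j$ the set of $q$ with $|q(0)|\le1$ that have at most $j$ jumps, each of size at most $\Lambda$.
\end{definition}

These vectors are given by Dyson series in $\phi$. For fixed $\nu$, the $N$-th term has norm at most $(C\mu^{1/2}t)^N/\sqrt{N!}$. It contains at most $N$ bosons, all with $|k|\le\Lambda$, and it is supported where $|p+P_f|\le C\nu+|q(0)|$. This justifies all differentiations and commutations below, and it shows that $\Psi_\bc^q(t)\in D(H)$. Since $\Gamma_c\ge0$, we have $\|\Psi^q_\bc(t)\|\le1$.

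\subsection{The pull-through formula}
Fix $\bc$, $q$ and $t\in I_n$. For $0<\sigma\le t$ and $\bar p=p-q(t)$, let
\[
\Phi_\sigma(k)=\Psi_\bc^{\,q+k\1_{[t-\sigma,\infty)}}(t),\qquad
\Phi^0_\sigma(k)=e^{-i\sigma(e_{c_n}(\bar p-k)-e_{c_n}(\bar p))}\,\Psi_\bc^q(t).
\]
The first vector has received an additional kick at time $t-\sigma$. The second is its approximation for small $\sigma$.

\begin{proposition}[Pull-through formula]\label{prop:pull}
For almost every $k$,
\begin{equation}\label{eq:pull}
b_k\Psi^q_\bc(t)=-i\mu^{1/2}V(k)\int_0^te^{-i\mu\sigma\omega(k)}\,\Phi_\sigma(k)\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:shift}, the vector $b_k\Psi_\bc^q$ satisfies on $I_i$
\[
i\partial_t\,b_k\Psi_\bc^q=\big(h_{c_i}(p-q-k)+\mu H_f+\mu\omega(k)+\mu^{1/2}\phi\big)b_k\Psi_\bc^q+\mu^{1/2}V(k)\Psi_\bc^q .
\]
At time $t_i$ it is multiplied by $\chi_{c_i}((p-q-k)/\nu)$, and it vanishes at time zero. Duhamel's formula gives \eqref{eq:pull}.
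\end{proof}

Iterating \eqref{eq:pull} gives $\|b_{k_1}\cdots b_{k_N}\Psi_\bc(t)\|\le\prod_i\mu^{1/2}t|V(k_i)|$. Hence $\|\mathcal N^4\Psi_\bc(t)\|\le C(1+\mu t^2)^4$. On these vectors $|p|\le C\nu+\Lambda\mathcal N$, so we obtain the rough bound
\begin{equation}\label{eq:rough}
\|(\nu^2+p^2)^2\Psi_\bc(t)\|\le C\nu^{24}.
\end{equation}

The next proposition is the only place where \eqref{eq:chord} is used. It says that old kicks contribute little once we integrate over $k$. We postpone its proof to Section \ref{sec:memory}.

\begin{proposition}[Short memory]\label{prop:memory}
Let $\bc$ be admissible, $|\alpha|\ge1$ and $\nu^{\delta-1}\le\sigma\le t$. There is a function $M_\sigma$, supported in $|k|\le\Lambda$, with $\|M_\sigma\|_{L^1}\le C(\nu\sigma)^{-3}$ and
\[
\int k^\alpha V(k)^2e^{-i\mu\sigma\omega(k)}\,\Phi_\sigma(k)\,dk=\int M_\sigma(k)\,\Phi_\sigma(k)\,dk+O(\nu^{-\infty}).
\]
If $[t-\sigma,t]\subset I_n$, this also holds with $\Phi_\sigma^0$ in place of $\Phi_\sigma$, for the same $M_\sigma$. The bounds are uniform in $q$, $t$ and $\sigma$.
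\end{proposition}

\section{Effective dynamics along a history}\label{sec:eff}

The goal of this section is to compute the limit of matrix elements between two admissible histories $\bc$ and $\bc'$ of the same length $n+1$. We consider times $t\in I_n$. The symbols $z,e,h,\Gamma,G_R$ and $w=w_{\nu^\delta}$ refer to the point $c_n$, and primed symbols refer to $\bc'$. Note that
\[
1\le w\le\nu^{40},\qquad w=\nu^{40}\ \text{ for }|z|\ge1,\qquad |\partial_p^\beta w|\le C\nu^{(\delta-1)|\beta|}w .
\]
In particular, $w(p-k)\le Cw(p)$ for $|k|\le\Lambda$. We measure all errors by
\[
Z_j=1+\sup\big\{\|w\,\Psi^q_\bc(t)\|:\ q\in\cQ_j,\ t\in I_n\big\}.
\]

For $q,q'\in\cQ_j$ we abbreviate $\Psi=\Psi^q_\bc$ and $\Psi'=\Psi^{q'}_{\bc'}$. Constants may depend on $j$, but not on $q$ or $q'$. For a bounded function $f=f_t(p)$,
\begin{equation}\label{eq:der}
\frac{d}{dt}\langle\Psi',f\Psi\rangle=\Big\langle\Psi',\Big(\partial_tf+i\big(\overline{h'(p-q')}-h(p-q)\big)f\Big)\Psi\Big\rangle+i\mu^{1/2}\langle\Psi',[\phi,f]\Psi\rangle .
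\end{equation}
We will express the last term through the operators $A_\alpha=\int k^\alpha V(k)\,b_k\,dk$.

\subsection{The field at the particle}

\begin{lemma}\label{lem:comm}
For $|\alpha|\ge1$,
\begin{equation}\label{eq:A}
\|wA_\alpha\Psi\|\le C\mu^{1/2}\nu^{\delta-1}Z_{j+1}.
\end{equation}
If $|\partial_p^\beta f|\le\theta\,\nu^{-(|\beta|-1)/4}\,ww'$ for $1\le|\beta|\le25$, then
\begin{multline}\label{eq:taylor}
i\mu^{1/2}\langle\Psi',[\phi,f]\Psi\rangle=i\mu^{1/2}\sum_{1\le|\alpha|\le24}\frac{(-1)^{|\alpha|}}{\alpha!}\Big(\langle\Psi',(\partial^\alpha f)A_\alpha\Psi\rangle-\langle A_\alpha\Psi',(\partial^\alpha f)\Psi\rangle\Big)\\
+O\big(\theta\mu\nu^{-3}Z_{j+1}Z'_{j+1}\big).
\end{multline}
In particular,
\begin{equation}\label{eq:comm}
\mu^{1/2}\big|\langle\Psi',[\phi,f]\Psi\rangle\big|\le C\theta\mu\nu^{\delta-1}Z_{j+1}Z'_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:pull},
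\begin{equation}\label{eq:Aint}
A_\alpha\Psi=-i\mu^{1/2}\int_0^td\sigma\int k^\alpha V^2e^{-i\mu\sigma\omega}\,\Phi_\sigma(k)\,dk ,
\end{equation}
and $\|w\Phi_\sigma(k)\|\le Z_{j+1}$ for $|k|\le\Lambda$ and almost every $\sigma$. We use this bound directly for $\sigma\le\nu^{\delta-1}$. For larger $\sigma$ we first apply Proposition \ref{prop:memory}. Its remainder stays negligible after multiplication by $w$ and integration over $\sigma$. This proves \eqref{eq:A}.

With $\delta_kf=f(p-k)-f(p)$, relation \eqref{eq:shift} gives
\[
\langle\Psi',[\phi,f]\Psi\rangle=\int V(k)\big(\langle\Psi',(\delta_kf)\,b_k\Psi\rangle-\langle b_k\Psi',(\delta_kf)\Psi\rangle\big)\,dk .
\]
Expand $\delta_kf$ in $k$ up to order $24$. The remainder is at most $C\theta\nu^{-6}ww'$. By \eqref{eq:pull}, $\|wb_k\Psi\|\le C\mu^{1/2}\nu^3|V(k)|Z_{j+1}$, and likewise for $\Psi'$. This gives \eqref{eq:taylor}. Together with \eqref{eq:A} it implies \eqref{eq:comm}.
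\end{proof}

We now show that, to leading order, $A_\alpha$ acts as a function of the momentum. Let
\[
\Theta_\alpha(p)=\int_0^{\sigma_0}d\sigma\int k^\alpha V(k)^2\,e^{i\sigma(k\cdot p-\mu\omega(k)-k^2/2)}\,dk .
\]
We call a time $t$ \emph{regular} for $q$ if $[t-\sigma_0,t]\subset I_n$ and $q$ is constant on this interval.

\begin{lemma}\label{lem:markov}
If $t$ is regular and $|\alpha|\ge1$, then
\[
\big\|\1(|z|\le\tfrac32)\,w\,\big(A_\alpha+i\mu^{1/2}\Theta_\alpha(p-q)\big)\Psi\big\|\le C\mu\,\nu^{-19/8}Z_{j+2}.
\]
\end{lemma}

\begin{proof}
We first claim that for $\sigma<\sigma_0$ and $|k|\le\Lambda$
\begin{equation}\label{eq:short}
\big\|w\big(\Phi_\sigma(k)-\Phi^0_\sigma(k)\big)\big\|\le C(\mu\nu^{\delta-1})^{1/2}(\sigma+\nu^{\delta-1})\,Z_{j+2}.
\end{equation}
Let $s=t-\sigma$ and $\Psi^k=\Psi_\bc^{q+k\1_{[s,\infty)}}$. For $s\le u\le t$ let $E_u=e^{-i(u-s)(e(\bar p-k)-e(\bar p))}$. Since $|E_u|=1$,
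\[
\|w(\Psi^k-E_u\Psi)\|^2=\langle\Psi^k,w^2\Psi^k\rangle+\langle\Psi,w^2\Psi\rangle-2\,\mathrm{Re}\,\langle\Psi^k,w^2E_u\Psi\rangle ,
\]
where all vectors are taken at time $u$. This expression vanishes at $u=s$.

We differentiate the three terms by \eqref{eq:der}. In the third one, $\partial_uE_u$ cancels the kinetic energies. The absorbing potentials contribute at most $C\mu\nu^{2\delta-2}Z_{j+1}^2$. By \eqref{eq:e}, $|\partial^\beta E_u|\le C\sigma(\sigma+\nu^{-1})^{|\beta|-1}$ for $|\beta|\ge1$. So \eqref{eq:comm} applies to $w^2$ and to $w^2E_u$, with $\theta=C(\sigma+\nu^{\delta-1})$ and $j+1$ in place of $j$. The derivative is therefore at most $C(\sigma+\nu^{\delta-1})\mu\nu^{\delta-1}Z_{j+2}^2$. Integration from $s$ to $t$ gives \eqref{eq:short}.

In \eqref{eq:Aint} we now drop the part $\sigma>\sigma_0$, and we replace $\Phi_\sigma$ by $\Phi_\sigma^0$ in the rest. We apply Proposition \ref{prop:memory} whenever $\sigma\ge\nu^{\delta-1}$. After multiplication by $w$, the error has norm at most
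\[
C\mu^{1/2}\Big(\nu^{-3}\sigma_0^{-2}+(\mu\nu^{\delta-1})^{1/2}\Big[\nu^{2\delta-2}+\int_{\nu^{\delta-1}}^{\sigma_0}(\nu\sigma)^{-3}\sigma\,d\sigma\Big]\Big)Z_{j+2}\le C\mu\,\nu^{-\frac52+\frac52\delta}Z_{j+2}.
\]
The exponent equals $-19/8$. On $\{|z|\le\frac32\}$ we have $\Phi^0_\sigma(k)=e^{i\sigma(k\cdot\bar p-k^2/2)}\Psi$ by \eqref{eq:e}. There, the remaining term is $-i\mu^{1/2}\Theta_\alpha(\bar p)\Psi$.
\end{proof}

\subsection{The effective equation}
For $1\le|\alpha|\le2$ we define
\begin{equation}\label{eq:anu}
a^\nu_\alpha(y)=\frac{(-1)^{|\alpha|}}{\alpha!}\,T\mu\,\nu^{-|\alpha|}\;2\,\mathrm{Re}\,\Theta_\alpha(\nu y),\qquad
\cL_\nu=\sum_{1\le|\alpha|\le2}a_\alpha^\nu(y-q/\nu)\,\partial_y^\alpha .
\end{equation}
Lemma \ref{lem:gen} below, which does not rely on this section, shows that $a^\nu_\alpha\to a_\alpha$ uniformly on $\cS$.

\begin{proposition}\label{prop:eq}
Let $q,q'\in\cQ_j$ with $|q-q'|\le C/L$. Let $F_u(y)$ be smooth and bounded. Assume that $\nabla_y F_u$ is supported in $\{|z|,|z'|\le\frac32\}$ and that $|\partial_y^\beta F_u|\le C\nu^{\delta|\beta|}ww'$ for $1\le|\beta|\le25$. Then, for $\tau_n\le\tau<\tau_{n+1}$,
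\begin{multline*}
\langle\Psi',F_u\Psi\rangle\Big|_{u=\tau_n}^{\tau}=\int_{\tau_n}^\tau\Big\langle\Psi',\Big(\partial_uF_u+\cL_\nu F_u+iT\big(\overline{h'(p-q')}-h(p-q)\big)F_u\Big)\Psi\Big\rangle\,du\\
+O\big(\nu^{-1/4}Z_{j+2}Z'_{j+2}\big),
\end{multline*}
where $\Psi$, $\Psi'$, $q$ and $q'$ are evaluated at time $uT$.
\end{proposition}

\begin{proof}
We integrate \eqref{eq:der} over a time interval of length at most $T$, and insert \eqref{eq:taylor} with $\theta=C\nu^{\delta-1}$. At times that are regular for both $q$ and $q'$, we apply Lemma \ref{lem:markov} to the terms with $|\alpha|\le2$. They become
\[
\mu\sum_{1\le|\alpha|\le2}\frac{(-1)^{|\alpha|}}{\alpha!}\,\nu^{-|\alpha|}\Big\langle\Psi',\Big(\Theta_\alpha(p-q)+\overline{\Theta_\alpha(p-q')}\Big)(\partial_y^\alpha F_u)\Psi\Big\rangle .
\]
After replacing $q'$ by $q$ in $\Theta_\alpha$, this is $T^{-1}\langle\Psi',(\cL_\nu F_u)\Psi\rangle$. Up to the factor $CZ_{j+2}Z'_{j+2}$, the integrated errors are the following.
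\begin{itemize}
\item The remainder in \eqref{eq:taylor} gives $T\nu^{\delta-1}\mu\nu^{-3}=\nu^{\delta-1}/\mu$.
\item By \eqref{eq:A}, the terms with $|\alpha|\ge3$ give $T\nu^{3\delta-3}\mu\nu^{\delta-1}=\nu^{4\delta-1}/\mu$.
\item Lemma \ref{lem:markov} gives $T\mu^{1/2}\nu^{\delta-1}\mu\nu^{-19/8}=\mu^{-1/2}\nu^{-13/40}$.
\item Since $|\nabla\Theta_\alpha|\le C$, replacing $q'$ by $q$ gives $T\mu\nu^{\delta-1}/L=\mu\nu^{\delta-2}$.
\item The irregular times have measure at most $C\sigma_0$. By \eqref{eq:comm} and the boundedness of $a^\nu_\alpha$, they contribute $\sigma_0\mu\nu^{2\delta-2}$.
\end{itemize}
Each of these is $O(\nu^{-1/4})$.
\end{proof}

The first consequence is that the absorbing potential confines the momentum.

\begin{proposition}[Confinement]\label{prop:conf}
For every admissible history and every $j$, we have $Z_j\le C$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:eq} with $\bc'=\bc$, $q'=q$ and $F=w^2$. The vector $\Psi(t_n)$ is supported in $|z|\le\frac14$, so $\|w\Psi(t_n)\|\le C$. The function in the integrand is
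\[
\cL_\nu w^2-2G_{\nu^\delta}(y-q/\nu)\,w^2\le C+C\nu^{3\delta-1}w^2 ,
\]
by \eqref{eq:super} and $|\nabla G_{\nu^\delta}|\le C\nu^{3\delta}$. Taking the supremum over $q$ and $t$, we obtain
\[
Z_j^2\le C_j\big(1+\nu^{-1/4}Z_{j+2}^2\big).
\]
We iterate this $320$ times and then use the trivial bound $Z_{j+640}\le1+\nu^{40}$.
\end{proof}

The second consequence is a Feynman--Kac formula. For $\tau_n\le\tau\le\tau_{n+1}$, let
\[
\Pi_\bc(\tau)=\prod_{i=0}^n\chi_{c_i}(y_{\tau_i})\;\exp\Big(-\int_0^\tau G_\infty(y_u)\,du\Big),
\]
where at time $u$ the function $G_\infty$ is centered at $c(u)$. Let $\Pi^R_\bc$ be the same expression with $G_R$. Then $\Pi^R_\bc\to\Pi_\bc$ on every path. If the integral is finite, this follows from \eqref{eq:GR} by dominated convergence. Otherwise it follows from Fatou's lemma.

\begin{proposition}\label{prop:FK}
Let $F$ be smooth and bounded, $\xi\in\R^3$ and $\tau_n\le\tau\le\tau_{n+1}$, with left limits understood at $\tau_{n+1}$. Then
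\[
\lim_{\nu\to\infty}\big\langle\Psi_{\bc'}(\tau T),F\,e^{i\xi\cdot X/L}\,\Psi_\bc(\tau T)\big\rangle=\E\big[F(y_\tau)\,e^{i\xi\cdot x_\tau}\,\Pi_\bc(\tau)\,\Pi_{\bc'}(\tau)\big].
\]
\end{proposition}

\begin{proof}
Take $q\equiv\xi/L$ and $q'=0$. By Condition \ref{cond:data}, $e^{i\xi\cdot X/L}\Psi_0=\Psi_0+o(1)$. Hence \eqref{eq:shift} gives $e^{i\xi\cdot X/L}\Psi_\bc=\Psi+o(1)$.

Fix $R$, and for $\tau_n\le u\le\tau$ let
\[
F_u(y)=\E_y\Big[F(y_{\tau-u})\exp\int_0^{\tau-u}\big(i\xi\cdot y_s-G_R(y_s)-G'_R(y_s)\big)\,ds\Big],
\]
where $\E_y$ refers to the process started at $y$. This function is smooth, independent of $\nu$ and bounded by $\|F\|_\infty$. It solves
\[
(\partial_u+\cL+i\xi\cdot y-G_R-G_R')F_u=0 .
\]

We apply Proposition \ref{prop:eq} to $\zeta F_u$, where the smooth cutoff $\zeta$ equals one on $O=\{|z|,|z'|<1\}$ and is supported in $\{|z|,|z'|\le\frac32\}$. Outside $O$, all functions that occur are $O(\nu^{2\delta})$, while $ww'\ge\nu^{40}$. By Proposition \ref{prop:conf} this region contributes $o(1)$, and $\zeta$ may be dropped from the boundary terms. On $O$,
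\[
iT\big(\overline{h'(p)}-h(p-q)\big)=i\xi\cdot y-G_{\nu^\delta}-G'_{\nu^\delta}+o(1),\qquad \cL_\nu F_u=\cL F_u+o(1).
\]
By \eqref{eq:GR}, the function in the integrand is therefore bounded on $O$ by $o(1)+CR^{-1}\|F\|_\infty ww'$. We conclude that
\[
\limsup_{\nu\to\infty}\big|\langle\Psi',F\Psi\rangle(\tau T)-\langle\Psi',F_{\tau_n}\Psi\rangle(t_n)\big|\le CR^{-1}\|F\|_\infty ,
\]
with $C$ independent of $R$ and $F$.

Next, $\langle\Psi',F_{\tau_n}\Psi\rangle(t_n)=\langle\Psi',\chi_{c'_n}\chi_{c_n}F_{\tau_n}\Psi\rangle(t_n-)+o(1)$. Initial segments of admissible histories are admissible, so we can repeat the argument on $I_{n-1},\dots,I_0$. At time zero we use Condition \ref{cond:data}. By the Markov property, the result is the asserted formula with $\Pi^R$ in place of $\Pi$, up to an error $CR^{-1}\|F\|_\infty$. Now let $R\to\infty$.
\end{proof}

\section{Analysis of the effective generator}\label{sec:gen}

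Here we identify the limit of the coefficients \eqref{eq:anu}. We need the decay of the two-point function at spacelike distances. Call a function $\mathfrak g$ a \emph{symbol} if it is smooth on $\R^3\setminus\{0\}$, vanishes for $|k|\geq\Lambda$ and satisfies $|\partial^\beta\mathfrak g|\le C_\beta|k|^{-|\beta|}$. By Condition \ref{cond:field}, $k^\alpha V^2$ is a symbol whenever $|\alpha|\ge1$.

\begin{lemma}\label{lem:decay}
Let $\mathfrak g$ be a symbol and $0<a<1$. For $|s|\le(1-a)|x|$,
\[
\Big|\partial_x^\beta\int\mathfrak g(k)\,e^{i(k\cdot x-s\omega(k))}\,dk\Big|\le C(1+|x|)^{-3-|\beta|}.
\]
The constant depends on $\mathfrak g$ only through its symbol bounds.
\end{lemma}

\begin{proof}
Decompose $\mathfrak g$ smoothly into dyadic pieces with $|k|\sim\rho\le2\Lambda$, and substitute $k=\rho k'$. The phase is $\rho|x|$ times a function of $k'$ whose gradient has length at least $a$ and whose derivatives of positive order are uniformly bounded. Repeated integration by parts bounds each piece by $C\rho^{3+|\beta|}(1+\rho|x|)^{-4-|\beta|}$. Summing over $\rho$ gives the claim.
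\end{proof}

\begin{lemma}\label{lem:gen}
In both regimes, the coefficients $a_\alpha$ are smooth for $|y|>v_*$, and $a_\alpha^\nu\to a_\alpha$ uniformly on $\cS$.
\end{lemma}

\begin{proof}
Let $\mathcal E(k)=\mu\omega(k)+k^2/2$. The substitution $\sigma=s/\nu$ gives
\begin{equation}\label{eq:anu2}
a^\nu_\alpha(y)=\frac{(-1)^{|\alpha|}}{\alpha!}\,\frac{\nu^{2-|\alpha|}}{\mu}\int_{|s|\le\nu^{3/4}}ds\int k^\alpha V^2\,e^{isk\cdot y}\,e^{-is\mathcal E/\nu}\,dk .
\end{equation}

\emph{Regime I.} Write $e^{-is\mathcal E/\nu}=1-is\mathcal E/\nu+(s/\nu)^2\mathfrak r_s(k)$. The functions $k^\alpha V^2$, $k^\alpha V^2\mathcal E$ and $k^\alpha V^2\mathfrak r_s$ are symbols, uniformly for $|s|\le\nu$. By Lemma \ref{lem:decay}, their Fourier transforms at $sy$ are $O((1+|s|)^{-3})$. For $\hat f(x)=\int f(k)e^{ik\cdot x}dk$ we use Fourier inversion in the direction of $y$,
\[
\int_\R\hat f(sy)\,ds=\frac{2\pi}{r}\int_{y^\perp}f,\qquad r=|y| .
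\]
Note that $\gamma=2\pi\int_{y^\perp}V^2\omega$ and $D=\frac\pi2\int_{y^\perp}V^2k^2$.

For $|\alpha|=2$, only the first term of the expansion survives, and we find
\[
\sum_{|\alpha|=2}a^\nu_\alpha\,\partial^\alpha\ \longrightarrow\ \frac{D}{\mu r}\sum_{i,l}\Big(\delta_{il}-\frac{y_iy_l}{r^2}\Big)\partial_i\partial_l=\frac{D}{\mu r^3}\Delta_{\mathbb S^2}+\frac{2D}{\mu r^2}\,\partial_r .
\]
For $|\alpha|=1$, the first term is odd in $s$ and integrates to zero, and the third contributes $O(\nu^{-1}\log\nu)$. With the radial function $f=V^2\mathcal E$, the second term yields in the limit the vector
\[
\frac1\mu\int_\R s\,(\nabla\hat f)(sy)\,ds=-\frac{y}{\mu r^2}\int_\R\hat f(sy)\,ds=-\Big(\gamma+\frac{2D}{\mu}\Big)\frac{y}{r^3}.
\]
Here we integrated by parts. This is allowed because $\nabla\hat f=O(|x|^{-3})$, and hence $\hat f=O(|x|^{-2})$. The sum of the two contributions is \eqref{eq:LI}.

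\emph{Regime II.} Apply Lemma \ref{lem:decay} to the symbols $k^\alpha V^2e^{-isk^2/(2\nu)}$, with $x=sy$ and $|y|\ge r_1>1$. The inner integral in \eqref{eq:anu2} is then $O((1+|s|)^{-3})$. Hence $a^\nu_\alpha=O(\nu^{-1})$ for $|\alpha|=2$. By dominated convergence, the first-order coefficients converge uniformly to the vector
\[
-\int_\R ds\int k\,V^2e^{is(k\cdot y-\omega)}\,dk=-2\pi\int k\,V^2\,\delta(k\cdot y-\omega)\,dk=-\gamma(r)\,\frac{y}{r^3}.
\]
To verify these equalities, insert a Gaussian cutoff in $s$ and integrate over the angles first. By Lemma \ref{lem:decay}, the left side can be differentiated in $y$ arbitrarily often, which proves smoothness.
\end{proof}

\section{Effective dynamics for the full evolution}\label{sec:full}

We now approximate $\Psi(t)=e^{-itH}\Psi_0$ in norm by a sum over admissible histories. We know nothing about the later evolution of a discarded piece of the wave function. The discarded \emph{amplitudes}, and not just the probabilities, must therefore have a small sum.

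\subsection{Choosing the histories}
Consider finite sets $\cB_n$, $0\le n\le\bar\tau/\kappa$, of admissible histories of length $n+1$. We call them a \emph{selection} if every element of $\cB_n$, $n\ge1$, extends an element of $\cB_{n-1}$, and if $\cB_0$ contains all lattice points $c$ with $|c-y_0|\le\kappa$. For $n\ge1$, let $\mathcal D_n$ be the event that
\[
\Pi_\bc(\tau_n)\,\chi_c(y_{\tau_n})\ne0\qquad\text{for some }\bc\in\cB_{n-1}\text{ and some }c\text{ with }(\bc,c)\notin\cB_n .
\]

\begin{lemma}\label{lem:select}
For every $\eta>0$ there is $\ve>0$ with the following property. For every sufficiently small $\kappa\in2^{-\mathbb N}$ there is a selection with $\sum_n\Prob(\mathcal D_n)^{1/2}\le\eta$.
\end{lemma}

\begin{proof}
In regime II, we keep the histories with $|c_i-y_{\tau_i}|\le\kappa$ for all $i$. They are admissible for small $\ve$, and every $\mathcal D_n$ is empty.

Consider regime I. In this proof, constants do not depend on $\ve$ or $\kappa$. We use small dyadic numbers $\ell_0\gg\ell_1$, and we choose the parameters in the order $\ell_0,\ell_1,\ve,\kappa$. We require in particular that $16\ve\tau'\le\ell_1^{6/5}$ and $16\ve\le r_1$. Let $\bar x(u)=\int_0^uc(s)\,ds$. We put $\bc$ into $\cB_n$ if the following rules hold at all grid times $u\le\tau_n$.
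\begin{enumerate}
\item[(a)] $\big||c(u)|-r(u)\big|\le\kappa$.
\item[(b)] If $\ell\in[\kappa,\ell_0]$ is dyadic and $u$ is a positive multiple of $\ell$, then $|c(u)-c(u-\ell)|\le\ell^{1/4}$.
\item[(c)] If $u\ge\ell_0/2$ is a multiple of $\ell_1$, then the segment $\bar x(u)+[0,\ell_1]\,c(u)$ has distance at least $\ell_1^{6/5}$ from $\bar x([0,u-\ell_0/2])$.
\end{enumerate}

\emph{Admissibility.} By (a), $\cB_n$ is finite, and $B(c_i,2\ve)\subset\cS$ for small $\ve$. An interval between grid times is a union of dyadic intervals, with at most two of each length. So (b) gives $|c(u)-c(u')|\le C|u-u'|^{1/4}$ for grid times with $|u-u'|\le\ell_0$.

Let $0\le s<s'<\tau_{n+1}$. If $s'-s\le\ell_0$, it follows for small $\ell_0$ that
\[
|\bar x(s')-\bar x(s)|\ge(r_1-C\ell_0^{1/4})(s'-s)\ge8\ve(s'-s).
\]
If $s'-s>\ell_0$, let $u$ be the largest multiple of $\ell_1$ with $u\le s'$. Then $u\le\tau_n$ and $s\le u-\ell_0/2$. The point $\bar x(s')$ lies within $C\ell_1^{5/4}$ of the segment in (c). For small $\ell_1$ we get $|\bar x(s')-\bar x(s)|\ge\frac12\ell_1^{6/5}\ge8\ve(s'-s)$. This proves \eqref{eq:chord}.

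\emph{A density bound.} Let $\hat y=y/|y|$, and let $J_1,J_2,J_3$ be the rotation vector fields on $\mathbb S^2$. The process $(\hat y_u,x_u)$ has the generator
\[
\frac{D}{\mu\,r(u)^3}\sum_iJ_i^2+r(u)\,\hat y\cdot\nabla_x ,\qquad D>0 .
\]
We use H\"ormander's theorem \cite{Hormander}: an operator $\sum_iY_i^2+Y_0$ is hypoelliptic if the smooth vector fields $Y_0,Y_1,\dots$ and their iterated brackets span the tangent space at each point. Here the $J_i$ span the tangent space of $\mathbb S^2$. The brackets $[J_i,\hat y\cdot\nabla_x]$ span the $x$-directions orthogonal to $\hat y$, and $\sum_i[J_i,[J_i,\hat y\cdot\nabla_x]]=-2\hat y\cdot\nabla_x$. The drift supplies $\partial_u$. So the forward equation is hypoelliptic in $(u,\hat y,x)$.

Consequently, the process started at a time $u_0$ has a density that is jointly smooth for $u>u_0$. It is compactly supported in $x$. By Euclidean covariance, its supremum does not depend on the starting point. The density is thus bounded by a constant $C(\ell_0)$, uniformly over the finitely many $u_0\in\frac{\ell_0}4\mathbb N_0$ and over $u\le\bar\tau$ with $\ell_0/4\le u-u_0\le\ell_0/2$.

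\emph{The discarded amplitudes.} On $\mathcal D_n$, some history $(\bc,c)=(c_0,\dots,c_n)$ violates a rule at $u=\tau_n$, while $|c_i-y_{\tau_i}|\le\kappa$ for all $i\le n$. Moreover, $\Pi_\bc(\tau_n)\ne0$ forces $|y_s-c(s)|<\ve$ for almost every $s\le u$. Hence $|x_s-\bar x(s)|\le\ve\tau'$ for $s\le u$. Rule (a) cannot fail, because $|y_u|=r(u)$.

If (b) fails, then $|y_u-y_{u-\ell}|\ge\frac12\ell^{1/4}$. Since $\E|y_u-y_{u-\ell}|^{16}\le C\ell^8$, this has probability at most $C\ell^4$. For each $\ell$ there are at most $C/\ell$ such times $u$.

If (c) fails, then $x_u$ lies within $2\ell_1^{6/5}$ of the set
\[
\{x_s-a\,y_u:\ 0\le s\le u-\ell_0/2,\ 0\le a\le\ell_1\}.
\]
Condition on the path up to a time $u_0\in\frac{\ell_0}{4}\mathbb N_0$ with $\ell_0/4\le u-u_0\le\ell_0/2$. For each value of $\hat y_u$, the set is then a fixed Lipschitz image of a rectangle with sides at most $\tau'$ and $\ell_1$. Its $2\ell_1^{6/5}$-neighborhood has volume at most $C\ell_1^{11/5}$. By the density bound, the probability is at most $C(\ell_0)\ell_1^{11/5}$. There are at most $C/\ell_1$ such times $u$.

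Altogether,
\[
\sum_n\Prob(\mathcal D_n)^{1/2}\le C\sum_{\text{dyadic }\ell\le\ell_0}\ell^{-1}\ell^2+C(\ell_0)\,\ell_1^{-1}\ell_1^{11/10}\le C\ell_0+C(\ell_0)\,\ell_1^{1/10}.
\]
This is at most $\eta$ if first $\ell_0$ and then $\ell_1$ is chosen small enough.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm:high} and \ref{thm:fast}]
Let $0<\eta<\frac12$, and take $\ve$ and a selection from Lemma \ref{lem:select}. Define
\[
\Psi_{\rm app}(t)=\sum_{\bc\in\cB_n}\Psi_\bc(t)\quad(t\in I_n),\qquad\Psi_{\rm app}(0-)=\Psi_0 .
\]
All sums have finitely many terms, independently of $\nu$. Since the $\chi_c$ form a partition of unity, $0\le\sum_{\bc\in\cB_n}\Pi_\bc\le1$. By Duhamel's formula,
\begin{multline}\label{eq:duhamel}
\|\Psi(\bar\tau T)-\Psi_{\rm app}(\bar\tau T)\|\le\sum_{n}\|\Psi_{\rm app}(t_n)-\Psi_{\rm app}(t_n-)\|\\
+\int_0^{\bar\tau T}\sum_\bc\big\|(e-\tfrac12p^2)\Psi_\bc(t)\big\|\,dt+\int_0^{\bar\tau}\Big\|\sum_\bc G_{\nu^\delta}\Psi_\bc(\tau T)\Big\|\,d\tau ,
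\end{multline}
where $e$ and $G_{\nu^\delta}$ are centered at the last point of $\bc$. We estimate the three terms in turn.

\emph{The jumps.} The jump at $n=0$ tends to zero by Condition \ref{cond:data}. For $n\ge1$ it equals $-\sum_{\bc\in\cB_{n-1}}\rho_\bc\Psi_\bc(t_n-)$, where $\rho_\bc$ is the sum of the $\chi_c$ with $(\bc,c)\notin\cB_n$. By Proposition \ref{prop:FK}, its squared norm converges to
\[
\E\Big[\Big(\sum_{\bc\in\cB_{n-1}}\rho_\bc(y_{\tau_n})\,\Pi_\bc(\tau_n)\Big)^2\Big]\le\Prob(\mathcal D_n).
\]
So in the limit the jumps contribute at most $\eta$.

\emph{The kinetic energy.} We have $|e-\frac12p^2|\le C(\nu^2+p^2)\1(|z|\ge1)$. Proposition \ref{prop:conf} gives $\|\1(|z|\ge1)\Psi_\bc\|\le C\nu^{-40}$. By the Cauchy--Schwarz inequality and \eqref{eq:rough}, the integrand is at most $C\nu^{-20}\nu^{12}$. Since $T\le C\nu^3$, this term tends to zero.

\emph{The absorption.} The last integrand in \eqref{eq:duhamel} is bounded uniformly in $\nu$ and $\tau$, by Proposition \ref{prop:conf}. It therefore suffices to bound its upper limit at fixed $\tau\in[\tau_n,\tau_{n+1})$. By \eqref{eq:GR}, we can replace $G_{\nu^\delta}$ by $G_R$ at the cost $C/R$. Applying Proposition \ref{prop:FK} and letting $R\to\infty$, we get
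\begin{align*}
\limsup_{\nu\to\infty}\Big\|\sum_\bc G_{\nu^\delta}\Psi_\bc(\tau T)\Big\|^2&\le\sup_R\E\Big[\Big(\sum_\bc G_R(y_\tau)\Pi_\bc(\tau)\Big)^2\Big]\\
&\le\sup\,\E_y\Big[G_R(y_s)^2\,e^{-2\int_0^sG_\infty(y_u)du}\Big].
\end{align*}
The second step uses the Cauchy--Schwarz inequality with the weights $\Pi_\bc(\tau_n)$, and the Markov property at time $\tau_n$. The last supremum runs over $R$, over $s\le\kappa$, over the centers $c$ that occur, and over $|y-c|\le\kappa$.

For $R'\ge R$, Dynkin's formula and \eqref{eq:super} give $\E_y[w_{R'}(y_s)^2e^{-2\int_0^sG_{R'}}]\le C_\ve$. Moreover $G_R^2\le C_\ve\,w_{R'}\1(|z|\ge\frac14)$. Hence
\[
\E_y\Big[G_R(y_s)^2\,e^{-2\int_0^sG_{R'}}\Big]\le C_\ve\,\Prob_y\big(|y_s-y|\ge\ve/8\big)^{1/2}\le C_\ve\,\kappa^{1/2},
\]
where $C_\ve$ does not depend on $\kappa$, $R$ or $R'$. Letting $R'\to\infty$, we see that the last term of \eqref{eq:duhamel} has upper limit at most $C_\ve\kappa^{1/4}$.

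\emph{Conclusion.} We choose $\kappa$ so small that $C_\ve\kappa^{1/4}\le\eta$. Then
\[
\limsup_{\nu\to\infty}\|\Psi(\bar\tau T)-\Psi_{\rm app}(\bar\tau T)\|\le2\eta .
\]
Let $\Pi=\sum_\bc\Pi_\bc(\bar\tau)\in[0,1]$. By Proposition \ref{prop:FK},
\[
\lim_{\nu\to\infty}\big\langle\Psi_{\rm app}(\bar\tau T),Fe^{i\xi\cdot X/L}\Psi_{\rm app}(\bar\tau T)\big\rangle=\E\big[F(y_{\bar\tau})\,e^{i\xi\cdot x_{\bar\tau}}\,\Pi^2\big].
\]
The choice $F=1$, $\xi=0$ shows that $\E\,\Pi^2\ge1-4\eta$. So at $\tau=\bar\tau$, every limit point of the matrix element in \eqref{eq:main} lies within $8\eta\|F\|_\infty$ of the right side. Since $\eta$ is arbitrary, \eqref{eq:main} follows. The statements on the laws of $p/\nu$ and $X/L$ are the cases $\xi=0$ and $F=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
Take $\omega=0$ and $\mu=1$, so that $\gamma=0$ and $\tau_*=\infty$. Since $V^2$ is even, the field operators $\int V(k)(e^{ik\cdot x}b_k+e^{-ik\cdot x}b_k^*)\,dk$, $x\in\R^3$, commute. Their joint law in the vacuum is that of $U$. The subspace they generate from $\Omega$ can thus be identified with $L^2$ of the law of $U$, and the interaction with multiplication by $U(X)$.

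Almost surely, $U$ is smooth and grows at most linearly, so $p^2/2+U$ is essentially self-adjoint on $C_c^\infty(\R^3)$. The Trotter product formula then identifies $\Psi(t)$ with the random wave function $\psi(t)$. Expectations in $\Psi(t)$ are therefore disorder averages, and Theorem \ref{thm:high} applies.
\end{proof}

\section{Memory estimates}\label{sec:memory}

It remains to prove Proposition \ref{prop:memory}. The variable dual to the kick $k$ is the displacement of the particle since the time of the kick. We show that this displacement is confined to a ball on which Lemma \ref{lem:decay} applies.

\begin{proof}[Proof of Proposition \ref{prop:memory}]
Set
\[
\lambda=\nu\sigma\ge\nu^\delta,\qquad x_0=\nu\int_{t-\sigma}^tc(s/T)\,ds .
\]
By admissibility, $(v_*+8\ve)\lambda\le|x_0|\le r_2\lambda$.

\emph{Step 1: complex kicks.} Let $\mathcal G$ be a real Schwartz function whose Fourier transform is compactly supported and equal to one near the origin. Then $\mathcal G$ is entire, it has integral one, and its moments of positive order vanish. The functions $\mathcal G(\cdot+i\eta)$, $|\eta|\le1$, are bounded in Schwartz space. We write $\tilde f=f*\mathcal G$, with convolution in the variable $p$.

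Convolution with $\mathcal G$ preserves affine functions. Each derivative of $e_c-\nu c\cdot p$, of $\Gamma_c$ or of $\chi_c(p/\nu)$ gains a factor $\nu^{\delta-1}$ or better. By Taylor's formula, $\tilde h_c-h_c$, its gradient and $\tilde\chi_c-\chi_c$ are therefore $O(\nu^{-\infty})$, uniformly on $\R^3$.

Define $\tilde\Phi(k)$ like $\Phi_\sigma(k)$, but with $\tilde h_c$ and $\tilde\chi_c$ on the time interval $[t-\sigma,t]$. By Duhamel's formula, $\tilde\Phi(k)=\Phi_\sigma(k)+O(\nu^{-\infty})$ uniformly in $k\in\R^3$. It thus suffices to treat $\tilde\Phi$.

The functions $\tilde h_c$ and $\tilde\chi_c$ are entire, and the second derivatives of $h_c$ are bounded. For real $p$ and $|\eta|\le1$, Taylor's formula, \eqref{eq:e} and $\Gamma_c\ge0$ give
\[
\mathrm{Im}\,\tilde h_c(p-i\eta)\le-\eta\cdot\nabla e_c(p)+C\le-\nu\,\eta\cdot c+4\ve\nu,\qquad|\tilde\chi_c(p-i\eta)|\le C .
\]
The Dyson series shows that $\tilde\Phi$ is an entire function of $k$. Since $H_f$ and $\phi$ are symmetric, the growth of its norm in time is controlled by $\mathrm{Im}\,\tilde h_c$ alone. The number of factors $\tilde\chi_c$ does not depend on $\nu$. Hence
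\begin{equation}\label{eq:PW}
\|\tilde\Phi(k+i\eta)\|\le C\,e^{-\eta\cdot x_0+4\ve\lambda}\qquad(k\in\R^3,\ |\eta|\le1).
\end{equation}
If $[t-\sigma,t]\subset I_n$, the same bound holds for $\Phi_\sigma^0$ after $e_{c_n}$ is replaced by $\tilde e_{c_n}$. Only analyticity and \eqref{eq:PW} are used below, so both cases are covered.

\emph{Step 2: localization.} Let $M(k)=k^\alpha V^2e^{-i\mu\sigma\omega}$ and $W(x)=\int M(k)e^{ik\cdot x}dk$. The function $W$ and each of its derivatives are bounded, uniformly in $\sigma$ and $\nu$. For $\zeta\in C_c^\infty(\R^3)$, let
\[
M^\zeta(k)=(2\pi)^{-3}\int\zeta(x)W(x)e^{-ik\cdot x}\,dx .
\]
If $\zeta$ is supported in $B(a,2)$, then $|M^\zeta(k+i\eta)|\le C\|\zeta\|_{C^4}(1+|k|)^{-4}e^{\eta\cdot a}$ for $|\eta|\le1$. For $a\ne x_0$, we shift the contour by $\eta=-(a-x_0)/|a-x_0|$ and use \eqref{eq:PW}. This gives
\begin{equation}\label{eq:cell}
\Big\|\int M^\zeta\,\tilde\Phi\,dk\Big\|\le C\|\zeta\|_{C^4}\,e^{4\ve\lambda-|a-x_0|}.
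\end{equation}

Choose $\zeta_0\in C_c^\infty(B(0,6))$ equal to one on $B(0,5)$. Set $\zeta_*(x)=\zeta_0((x-x_0)/(\ve\lambda))$ and $\zeta_N(x)=\zeta_0(x/N)$. As $N\to\infty$, $M^{\zeta_N}\to M$ in $L^1$. For large $N$, the difference $\zeta_N-\zeta_*$ vanishes on $B(x_0,5\ve\lambda)$. We split it by a partition of unity on the unit scale and sum \eqref{eq:cell}. Letting $N\to\infty$, we find
\[
\Big\|\int\big(M-M^{\zeta_*}\big)\,\tilde\Phi\,dk\Big\|\le C\lambda^2e^{-\ve\lambda}=O(\nu^{-\infty}).
\]

\emph{Step 3: the size of the kernel.} On the support of $\zeta_*$ we have $(v_*+2\ve)\lambda\le|x|\le C\lambda$, whereas $\mu\sigma\le(v_*+\ve)\lambda$. Lemma \ref{lem:decay} therefore gives $|\partial^\beta(\zeta_*W)|\le C\lambda^{-3-|\beta|}$. It follows that
\[
|M^{\zeta_*}(k)|\le C_N(1+\lambda|k|)^{-N}\qquad\text{for every }N .
\]
Thus $\|M^{\zeta_*}\|_{L^1}\le C\lambda^{-3}$, and the region $|k|>\Lambda$ contributes $O(\nu^{-\infty})$ to this norm. The proposition follows with $M_\sigma=\1(|k|\le\Lambda)\,M^{\zeta_*}$.
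\end{proof}

\end{document}
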